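\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\renewcommand{\thesection}{\Roman{section}}
\renewcommand{\theequation}{\arabic{section}.\arabic{equation}}
\renewcommand{\thethm}{\arabic{section}.\arabic{thm}}
\newcommand{\R}{\mathbb R}
\newcommand{\rR}{\mathrm R}
\newcommand{\p}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\s}{\sigma}
\newcommand{\e}{\epsilon}
\newcommand{\T}{\mathcal T}
\newcommand{\bh}{\mathbf h}
\newcommand{\ez}{\mathbf e_3}
\newcommand{\ls}{\lesssim}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}

\begin{document}
\begin{center}
\textbf{\large LARGE TWISTED SOLUTIONS TO A SIMPLIFIED\\ ERICKSEN--LESLIE EQUATION}
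\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
\textbf{ABSTRACT:} We describe all finite-energy twisted $m$-equivariant solutions of the simplified Ericksen--Leslie system on $\R^3$ for $|m|\ge2$, with no smallness assumption. Every solution is global and smooth. As $t\to\infty$, the director resolves into finitely many harmonic maps which collapse onto the $x_3$-axis. The outermost scale is asymptotic to a multiple of $e^{-\mu^2t/m^2}$, where $\mu$ is the twist rate. We also determine the inner scales and all the phases. Chen, Kim and Yu had obtained this rate for $|m|\ge3$ and small perturbations of one concentrated harmonic map. Our range of $m$ is optimal: for $|m|=1$ there is finite-time blow-up, and a concentrated harmonic map shrinks like $\sqrt t\,e^{-\mu^2t}$.
\end{quote}

\section{INTRODUCTION}

\subsection{BACKGROUND AND MOTIVATION}

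The simplified Ericksen--Leslie system of Lin \cite{L} couples the velocity $u$ of a nematic liquid crystal to its $\mathbb S^2$-valued director $\phi$:
\begin{equation}\label{EL}
\phi_t+u\cdot\nabla\phi=\Delta\phi+|\nabla\phi|^2\phi,\qquad
u_t+u\cdot\nabla u+\nabla \mathrm p=\Delta u-\nabla\cdot(\nabla\phi\odot\nabla\phi),\qquad \nabla\cdot u=0 .
\end{equation}
Chen, Kim and Yu \cite{CKY} studied solutions on $\R^3$ which are twisted along the $x_3$-axis at a rate $\mu>0$ and are $m$-equivariant around it. With $\rR=\ez\times$, these have the form
\[
\phi=e^{(\mu x_3+m\theta)\rR}\vp(r,t),\qquad u=\frac{W(r,t)}{r^2}\,(-x_2,x_1,0)+V(r,t)\,\ez
\]
in cylindrical coordinates. Put $w=W/r^2$ and $\Omega=mw+\mu V$, and let $\Delta_d$ be the radial Laplacian of $\R^d$. Then \eqref{EL} reduces to
\begin{equation}\label{sys}
\left\{\begin{aligned}
&\vp_t+\Omega\,\rR\vp=\tau:=\Delta_2\vp+|\vp_r|^2\vp+\Big(\frac{m^2}{r^2}+\mu^2\Big)\big(\rR^2\vp+|\rR\vp|^2\vp\big),\\
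&w_t=\Delta_4w-mr^{-2}\langle\tau,\rR\vp\rangle,\\
&V_t=\Delta_2V-\mu\langle\tau,\rR\vp\rangle .
\end{aligned}\right.
\end{equation}
Since $(m,W)\mapsto(-m,-W)$ is a symmetry, we take $m>0$. The profile of the equivariant harmonic map is $\bh=(\bh_1,0,\bh_3)$, where
\[
\bh_1(\rho)=\sech(m\log\rho),\qquad \bh_3(\rho)=\tanh(m\log\rho).
\]

The main theorem of \cite{CKY} assumes that $m\ge3$, that $\vp_{in}$ is close to a rotation of $\bh(r/\s_{in})$ with $\s_{in}$ small, and that the velocity is close to an Oseen vortex. It shows that the solution is global and that its scale stays within a factor $1\pm\varepsilon$ of $\s_{in}e^{-\mu^2t/m^2}$. This leaves open the behavior of large solutions, the cases $m=1,2$, and the asymptotics of the phase. These are the subjects of the present article.

\subsection{MAIN RESULTS}

We identify $\R^3$ with $\mathbb C\times\R$ and write $\vp=(U,\vp_3)$. Unless another measure is shown, integrals and $L^2$ norms refer to $r\,dr$ on $(0,\infty)$. We set $\|z\|_X^2=\int|z_r|^2+r^{-2}|z|^2$ and
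\[
\beta=\frac{\mu^2}{m^2},\qquad \kappa=\frac{4m^2}{\pi}\sin\frac\pi m .
\]
Given $\omega\in\R$ and $r_0>0$, let $W^{os}=\omega(1-e^{-r^2/(4t+r_0^2)})$ be the Oseen vortex and let $W^*=W-W^{os}$. The energy is
\[
E=\frac12\int|\vp_r|^2+\Big(\frac{m^2}{r^2}+\mu^2\Big)|U|^2+V^2+\frac{(W^*)^2}{r^2}.
\]
If $E<\infty$, then $\vp$ tends to one of the poles $\pm\ez$ at $r=0$ and at $r=\infty$. After a reflection, $\vp(\infty)=\ez$. We denote by $W^{lin}$, $V^{lin}$ and $\Omega^{lin}$ the fields obtained from the same initial velocity when the terms $\langle\tau,\rR\vp\rangle$ are deleted from \eqref{sys}. The notation $A\sim B$ means $A/B\to1$, and $A\asymp B$ means $A\ls B\ls A$.

\begin{thm}\label{main}
Let $m\ge2$ and $\mu>0$. For all initial data with $E(0)<\infty$, the solution of \eqref{sys} is global and is smooth for $t>0$. There are an integer $N\ge0$ and a number $\delta>0$ such that the following hold as $t\to\infty$.

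\smallskip\noindent (i). The function $\vp_3(\cdot,t)$ has exactly $N$ zeros $\s_1(t)>\dots>\s_N(t)$. If $U(\s_j(t),t)=e^{i\Theta_j(t)}$ with $\Theta_j$ continuous, then
\[
\vp=\ez+\sum_{j=1}^N\Big(e^{i\Theta_j}\bh_1(r/\s_j),\ (-1)^{j-1}\big[\bh_3(r/\s_j)-1\big]\Big)+z,\qquad \|z\|_X\ls e^{-(\beta+\delta)t}.
\]
(ii). The velocity satisfies $\|V-V^{lin}\|_{L^2}\ls t^{-1}$ and $\|(W-W^{lin})/r\|_{L^2}\ls t^{-3/2}$.

\smallskip\noindent (iii). If $N\ge1$, there are $L_1>0$ and $\Theta_\infty\in\R$ such that
\[
\s_1=L_1e^{-\beta t}\big(1+O(e^{-\delta t})\big),\qquad
\Theta_1=\Theta_\infty-\int_1^t\Omega^{lin}(0,s)\,ds+O(t^{-1/2}).
\]
(iv). For $2\le j\le N$ we have $e^{i(\Theta_j-\Theta_{j-1})}\to-1$. If $m\ge3$, then
\[
\s_j\sim L_je^{-\beta_jt},\qquad\text{where}\quad \beta_j=\Big(\frac m{m-2}\Big)^{j-1}\beta,\quad \kappa L_j^{m-2}=(\beta_j-\beta)L_{j-1}^m .
\]
If $m=2$, then
\[
\log\frac1{\s_2}\sim\frac{32}{\pi\mu^2\s_1^2},\qquad \log\frac1{\s_j}\sim\frac{\s_{j-2}^2}{2\s_{j-1}^2}\quad(j\ge3).
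\]
\end{thm}

The integer $N$ is odd exactly when $\vp_{in}(0)=-\ez$, so every such solution becomes singular at $t=\infty$. The method also extends the uniform estimate of \cite{CKY} to $m=2$.

\begin{cor}\label{small}
Let $m\ge2$ and $\varepsilon,M>0$. There is $\delta_*>0$, depending on $m,\mu,\omega,r_0,\varepsilon,M$, with the following property. Suppose that $\vp_{in}(0)=-\ez$, that $E(0)\le2m+\delta_*$, and that $\|U_{in}\|_{L^2}\le M\s_{in}$ for a zero $\s_{in}$ of $\vp_{in,3}$. Then $N=1$, and for all $t\ge0$ every zero $\s$ of $\vp_3(\cdot,t)$ satisfies
\[
(1-\varepsilon)\,\s_{in}e^{-\beta t}\le\s\le(1+\varepsilon)\,\s_{in}e^{-\beta t}.
\]
\end{cor}

For $m=1$, global regularity and the exponential law both fail, even without fluid motion.

\begin{thm}\label{one}
Let $m=1$, $\mu>0$ and $W=V=0$, and consider solutions $\vp=(\sin\alpha,0,\cos\alpha)$.

\smallskip\noindent (i). There are smooth data with $\vp_{in}(0)=-\ez$, and with $E(0)$ arbitrarily close to its infimum $2$, whose solutions blow up in finite time.

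\smallskip\noindent (ii). Let $k\ge0$ and $\alpha_{in}=2\arctan(\s_{in}e^{-kr^2}/r)$ with $\s_{in}>0$ small. Then the solution is global, and every zero $\s$ of $\vp_3(\cdot,t)$ satisfies $\s\asymp\sqrt t\,e^{-\mu^2t}$ for $t\ge1$.
\end{thm}

In (ii) the datum has finite energy if $k>0$, and it is exactly $\bh(r/\s_{in})$ if $k=0$. We do not classify all solutions for $m=1$.

\subsection{SOME REMARKS ON THEOREM 1.1}

\noindent\textit{I. Two special cases.} Take $W=V=0$ and $\vp_{in}=(\sin\alpha,0,\cos\alpha)$ with $\alpha(0)=n\pi$ and $\alpha(\infty)=0$. This form is preserved. By the phase relation in (iv), all the harmonic maps change $\alpha$ in the same direction, so $N=|n|$. Hence every value of $N$ occurs.

If $V_{in}$ and $W^*_{in}$ have compact support, then (iii) and the heat kernel show that
\[
\Theta_1(t)+\Big(\frac{m\omega}4+\frac\mu2\int V_{in}\Big)\log t\quad\text{converges.}
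\]
The term $m\omega/4$ was found by Chen and Yu \cite{CY} for small solutions without twist. The twist makes the axial flux contribute at the same order.

\medskip\noindent\textit{II. Comparison with known results.} The data of \cite{CKY} are covered by Corollary \ref{small}. That paper fixes the scale by an orthogonality condition, and its scale agrees with ours up to a factor $1+O(\|z\|_{L^\infty})$, where $z$ is its remainder.

The closest large-data results concern the scalar harmonic map heat flow, that is, $\mu=0$, $u=0$ and $\vp_2=0$. Jendrej and Lawrie \cite{JL} proved a decomposition into harmonic maps for that equation. Global existence and the laws for the scales are due to Kim and Merle \cite{KM} for $m\ge3$ and to Jeong and Kim \cite{JK} for $m=2$; see \cite{Sa} for the disk. The constant $\kappa$ is the interaction constant of \cite{KM,JK}. Without twist, the largest scale for $m=2$ depends on the tail of the data and can oscillate \cite{GNT,JK}. Theorem \ref{main} shows that any positive twist removes this dependence from the rate.

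The scalar results do not apply to \eqref{sys}. Here each harmonic map is free to rotate, and its rotation is coupled to the swirl at leading order. For the effect of rotation on equivariant blow-up when $m=1$, see \cite{BW}. Theorem \ref{one}(i) is the twisted analogue of the theorem of Chang, Ding and Ye \cite{CDY}, and is also proved with a barrier.

\medskip\noindent\textit{III. Idea of the proof.} We estimate a vector $Z$ made of the quantities which dissipate energy. It solves a linear parabolic system. If a weighted supremum of $Z$ were too large, a Liouville lemma would place the maximum on one of the harmonic maps. The scale and phase of that map would then follow a planar ODE for all positive and negative times, with bounded scale. That ODE has no such solution.

Pointwise estimates based on Liouville theorems for linearized equations are familiar from \cite{DPW,WW}, and our choice of points is the doubling argument of \cite{PQS}. The first-order fields $q^\pm$ below and the use of a parallel frame come from \cite{CSU,GKT}. The energy inequality is that of \cite{CKY}.

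\subsection{ORGANIZATION OF THE ARTICLE}

Sect.~II contains the equation for $Z$ and the Liouville lemma. Sect.~III gives the energy estimates and local laws for the scales and phases. The three results above are proved in Sect.~IV. We assume $m\ge2$ until the proof of Theorem \ref{one}.

\section{EQUATIONS OF VARIABLES}

Rescaling by a length $\ell$ means replacing $(\vp,w,V)$ by $(\vp,\ell^2w,\ell V)$, evaluated at $(\ell r,t_0+\ell^2t)$. It preserves \eqref{sys}, with $\mu$ replaced by $\ell\mu$. Put
\[
v=\ez-\vp_3\vp,\qquad J=r\langle\vp_r,\rR\vp\rangle,\qquad b=\sqrt{m^2+\mu^2r^2},\qquad a=\frac br,\qquad c=\frac{\mu^2}b .
\]
Then $|v|=|U|$ and $\langle\tau,\rR\vp\rangle=J_r/r$. We introduce the variable $y=G(r)$, where $G'=a$ and $G=m\log r+O(r^2)$ as $r\to0$. Since $\Delta_2=a^2\p_y^2+c\,\p_y$, we have
\[
\tau=\xi+c\vp_y,\qquad\text{where}\quad \xi=a^2\T,\quad \T=\vp_{yy}+|\vp_y|^2\vp+\vp_3v .
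\]
The drift $c\vp_y\approx\beta r\vp_r$ is responsible for the rate $e^{-\beta t}$. The horizontal part of the director equation is
\begin{equation}\label{Ueq}
U_t+i\Omega U=\Delta_2U-a^2\big(1-|\vp_y|^2-|U|^2\big)U .
\end{equation}

Let $D_y$ be the covariant derivative along $\vp$. As $D_yv=-\vp_3\vp_y$, the fields $q^\pm=\vp_y\mp v$ satisfy
\begin{equation}\label{qeq}
D_yq^\pm=\T\pm\vp_3q^\pm .
\end{equation}
Suppose that $\T=0$ on $\R$ and $|\vp_y|+|U|\in L^2(dy)$. Then $|q^+||q^-|$ is constant and integrable, so one of $q^\pm$ vanishes identically. Thus $\vp$ is a pole or a \emph{bubble}
\[
Q=\big(e^{i\Theta}\sech(y-\bar y),\ \pm\tanh(y-\bar y)\big).
\]

Our main unknown is
\[
Z=(\xi,S,V_r),\qquad S=mrw_r .
\]
Let $\mathcal L=\p_y^2+\cdots$ be the linearization of $\T$ at $\vp$. By symmetry, $\mathcal L\vp_y=\T_y$ and $\mathcal L\rR\vp=\rR\T$. For a tangent field $\mathbf f$ and a scalar $g$ we have $\mathcal L(g\mathbf f)=g\mathcal L\mathbf f+g_{yy}\mathbf f+2g_yD_y\mathbf f$. We apply $\mathcal L$ to $\vp_t=\xi+c\vp_y-\Omega\rR\vp$ and differentiate the fluid equations in $r$. This gives
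\[
\begin{aligned}
a^{-2}\xi_t&=\mathcal L\xi-\Omega_{yy}\rR\vp-2\Omega_yD_y(\rR\vp)-a^{-2}\Omega\rR\xi+c(a^{-2}\xi)_y+c_{yy}\vp_y+2c_yD_y\vp_y,\\
S_t&=\Delta_2S-4r^{-2}S-m^2r\,\p_r\big[r^{-2}\big(\langle\xi,\rR\vp\rangle+cJ/b\big)\big],\\
(V_r)_t&=\Delta_2V_r-r^{-2}V_r-\mu\,\p_r\big(\langle\xi,\rR\vp\rangle+cJ/b\big),
\end{aligned}
\]
where $\Omega_y=(S+\mu rV_r)/b$. Suppose that $r\le2$ and that $\vp$ and $r^2\Omega$ are bounded together with their $r\p_r$-derivatives. Since $c_y,c_{yy}=O(r^2)$, the system takes the form
\begin{equation}\label{Zeq}
r^2Z_t=(r\p_r)^2Z+\mathsf A\,r\p_rZ+\mathsf BZ+f,\qquad |f|\ls r^2+|J|+r|J_r|\ls1,
\end{equation}
with bounded matrices $\mathsf A$ and $\mathsf B$.

We shall take limits of \eqref{Zeq} in the variable $\rho=r/r_n$, where $r_n\to0$. In these limits $f$ and $r^2\Omega$ disappear, and $\vp$ tends to a pole or a bubble which is independent of time. The terms coupling $V_r$ to the other components carry a factor $r$, so they also disappear. At a pole, each component of the limit solves
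\begin{equation}\label{free}
F_t=\Delta_2F-k^2\rho^{-2}F,\qquad k\in\{m,2,1\}.
\end{equation}
At a bubble $Q$ of scale one, the component $V_r$ still solves \eqref{free}. Write $h=\bh_1(\rho)$, $\xi=\zeta_1Q_y+\zeta_2\rR Q$ and $\zeta=\zeta_1+i\zeta_2$. The frame $(Q_y/h,\rR Q/h)$ is orthonormal and parallel, and the other two equations become
\begin{equation}\label{lim}
\rho h^2\zeta_t=\p_\rho\big[h^2(\rho\zeta_\rho-iS)\big],\qquad
S_t=\rho\,\p_\rho\big[\rho^{-3}(\rho^2S)_\rho-m^2\rho^{-2}h^2\zeta_2\big].
\end{equation}

Let $\Psi$ be a positive solution of $(\rho^3\Psi')'=m^2\rho h^2\Psi$ which is regular at $0$. It is increasing, and $\Psi'/\Psi\le m^2\rho^{-3}\int_0^\rho sh^2\,ds$. Hence it is bounded, and we normalize it by $\Psi(\infty)=1$. The solutions which are not multiples of $\Psi$ behave like $\rho^{-2}$ at $0$.

\begin{lemma}\label{liou}
Let $0<\gamma<1$, and consider solutions on $\{\rho>0,\ t\le0\}$.

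\noindent (i). A solution of \eqref{free} with $|F|\ls\rho^\gamma+\rho^{-\gamma}$ vanishes.

\noindent (ii). A solution of \eqref{lim} with $h|\zeta|+|S|\ls\rho^{-\gamma}$ has the form $\zeta=A_1+iA_2\Psi$, $S=A_2\rho\Psi'$, with real constants $A_1$ and $A_2$.
\end{lemma}

\begin{proof}[\bf Proof]
(i). The quotient $|F|/(\rho+\rho^{-1})$ tends to zero at both ends, uniformly in $t$. If its supremum is positive, then a limit of time translates of $F$ attains it. Since $\rho+\rho^{-1}$ is a supersolution, the strong maximum principle makes that limit a nonzero multiple of $\rho+\rho^{-1}$. This contradicts the growth bound.

(ii). It suffices to treat mollifications of the solution in time. By interior estimates, we may then assume that all derivatives $\p_t^l(\rho\p_\rho)^k$ of $h\zeta$ and $S$ are $O(\rho^{-\gamma})$. Denote the two brackets in \eqref{lim} by $H$ and $Y$, so that $H_\rho=\rho h^2\zeta_t$ and $\rho Y_\rho=S_t$.

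Directly, $|H|\ls h\rho^{-\gamma}$ and $|Y|\ls\rho^{-2-\gamma}$. In particular $H(0)=0$. For $\rho\le1$ we integrate $H_\rho$ from $0$ and $Y_\rho$ from $1$. Altogether,
\begin{equation}\label{HY}
|H|/h+\rho^2|Y|\ls\min\{\rho^{2-\gamma},\rho^{-\gamma}\},
\end{equation}
and the same bound holds for the time derivatives. Moreover,
\[
H_t=\rho h^2(\zeta_{t\rho}-iY_\rho),\qquad Y_t=\Delta_4Y-m^2\rho^{-3}\im H_\rho .
\]
In the energy identity for this system, the two coupling terms add up to $-(Y\im H)_\rho$. All boundary terms vanish by \eqref{HY}. Therefore
\[
\frac12\frac d{dt}\int_0^\infty\Big(\frac{|H|^2}{\rho h^2}+\frac{\rho^3Y^2}{m^2}\Big)d\rho
=-\int_0^\infty\Big(\frac{|H_\rho|^2}{\rho h^2}+\frac{\rho^3Y_\rho^2}{m^2}\Big)d\rho .
\]
The integral on the left is bounded by \eqref{HY}. Hence the right side tends to zero along some sequence $t_k\to-\infty$. Since $H$ and $Y$ decay uniformly as $\rho\to\infty$, they tend to zero pointwise along $t_k$. By dominated convergence, so does the integral on the left. That integral is nonincreasing in $t$, so $H=Y=0$.

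It follows that the solution is stationary, that $\zeta_1$ is constant, and that $S=\rho\,\p_\rho\zeta_2$. Also $\zeta_2$ solves the equation of $\Psi$. The bound on $S$ excludes the singular solutions.
\end{proof}

\section{ESTIMATES OF ENERGY AND MODULATION PARAMETERS}

\subsection{FUNDAMENTAL ENERGY ESTIMATES}

We first recall the local theory. If $E(0)<\infty$, the planar map $\psi=e^{m\theta\rR}\vp$ is initially uniformly continuous, with $\psi-\ez\in H^1(\R^2)$. The initial velocity is an $L^2$ field plus the Oseen vortex. Kato's iteration \cite{K} applies to the Cartesian equations for $(\psi,u)$ in the norm
\[
\sup_t\big\{\|\psi\|_{L^\infty}+t^{1/4}\|(\nabla\psi,u)\|_{L^4(\R^2)}\big\},
\]
since the terms containing $\mu$ are of lower order. It gives a maximal solution on an interval $[0,T)$, and this is the solution meant in Theorem \ref{main}. It is continuous in the energy space, and for $t>0$ it is smooth with all derivatives in $L^2$.

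If $T<\infty$ and $\nabla\psi$ stays bounded as $t\to T$, the solution can be continued. Indeed, $u\cdot\nabla u$ is a gradient under our ansatz, so $u$ solves a linear equation and stays bounded in $L^4$.

\begin{lemma}\label{basic}
Let $w^*=W^*/r^2$ and $\mathcal D=\int|\tau|^2+r^2(w_r^*)^2+V_r^2$. Then
\begin{equation}\label{energy}
E'+\tfrac12\mathcal D\le C(1+t)^{-2}\|U\|_{L^2}^2,\qquad \sup_{t<T}E+\int_0^T\mathcal D\,dt\ls E(0).
\end{equation}
Let $\bar r=\min\{r,1,\sqrt t\}$. There are constants $C_k$, depending only on the parameters and on a bound for $E(0)$, such that
\begin{align}
\bar r^k|\p_r^k\vp|+\bar r^{k+1}|\p_r^k(rw,V)|&\le C_k\qquad(k\ge0),\label{int1}\\
|U|+\bar r^k|\p_r^k\vp|&\le C_k[U]\qquad(k\ge1).\label{int2}
\end{align}
Here $[U]$ is the quadratic mean of $|U|$ over $(r-\bar r/2,r+\bar r/2)\times(t-\bar r^2/2,t)$.
\end{lemma}

\begin{proof}[\bf Proof]
Multiplying the equations for $\vp,w^*,V$ by $\tau,r^2w^*,V$ gives
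\[
E'+\mathcal D=m\int r^{-2}W^{os}\langle\tau,\rR\vp\rangle .
\]
Since $r^{-2}|W^{os}|\ls(1+t)^{-1}$, the inequalities of Young and Gronwall give \eqref{energy}.

After rescaling by $\bar r$, we have a one-dimensional system on a unit cylinder, in which $\vp_r$, $rw$ and $V$ are bounded in $L^\infty_tL^2$. The heat equation for $\vp$ has its right side in $L^\infty_tL^1$. Hence $\vp_r\in L^\infty_tL^p$ in the interior for all $p<\infty$. The heat equations for $rw$ and $V$ have right sides $\p_rf_1+f_2$ with $f_1,f_2\in L^\infty_tL^2$, so these functions are bounded in the interior. The usual $L^p$ and Schauder estimates now give \eqref{int1}.

Finally, linear estimates for \eqref{Ueq} bound $U$ and its derivatives by $[U]$. This gives \eqref{int2} when $[U]$ is small, since then $\vp_3=\pm(1-|U|^2)^{1/2}$. Otherwise \eqref{int2} follows from \eqref{int1}.
\end{proof}

We shall also use Hardy's inequality and the radial Sobolev inequality:
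\begin{equation}\label{hardy}
\int(w^*)^2\le\mathcal D,\qquad r|U|^2\le2\|U\|_{L^2}\|\vp_r\|_{L^2}.
\end{equation}

\subsection{DECOMPOSITION OF THE DIRECTOR}

Consider a sequence of smooth solutions of \eqref{sys} on $\{r\le2,\ |t|\le2\}$, with bounded twist rates. The index $n$ is usually suppressed, also in $\mu$ and $\beta$. We call the sequence \emph{concentrating} if the following hold on this cylinder:
\begin{itemize}
\item[(a)] \eqref{int1} holds with $\bar r=r$, and $\int_0^2(|\vp_r|^2+a^2|U|^2)\,r\,dr\le C$, uniformly in $n$ and $t$;
\item[(b)] $\iint(|\tau|^2+w^2+S^2+V_r^2)\,r\,dr\,dt\to0$;
\item[(c)] $r|U|\le\delta_n$ for some positive numbers $\delta_n\to0$.
\end{itemize}
We fix such a sequence for the rest of the section, and assume after a reflection that $\vp_3(1,t)>0$. All estimates are for large $n$. They are uniform for $r\le1$ and for $t$ in a compact subset of $(-2,2)$. Interpolation between (a), (b) and (c) on parabolic cylinders of size $r$ gives
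\begin{equation}\label{quasi}
r^2|Z|=o(1),\qquad r^2\big(|\Omega|+|\vp_t|\big)\le o(1)+Cr .
\end{equation}

\begin{lemma}\label{dec}
Along a subsequence, $\vp_3(\cdot,t)$ has a fixed number $N\ge0$ of zeros $\s_1>\dots>\s_N$ in $(0,1]$. They are simple, $\s_1\le\delta_n$, and $\s_j/\s_{j-1}\to0$. Put $y_j=G(\s_j)$, $U(\s_j)=e^{i\Theta_j}$, $\iota_j=(-1)^{j-1}$ and
\[
Q_j=\big(e^{i\Theta_j}\sech(y-y_j),\ \iota_j\tanh(y-y_j)\big).
\]
For each large $K$, we have $\vp-Q_j\to0$ with all $y$-derivatives on $|y-y_j|\le K$. On the complement $\mathcal N_K$ of these intervals in $\{r\le1\}$,
\begin{equation}\label{neck}
\big\|\,|U|+|\vp_y|\,\big\|_{(L^\infty\cap L^2)(\mathcal N_K,\,dy)}\le Ce^{-K}+o(1).
\end{equation}
\end{lemma}

\begin{proof}[\bf Proof]
By (a) and \eqref{quasi}, any sequence of $y$-translates of $\vp(\cdot,t_n)$, centered at radii tending to zero, has a subsequence converging smoothly to a pole or a bubble. At radii bounded below, $\vp\to\ez$ by (c). Thus the zeros are simple and widely separated. Each carries a fixed amount of energy, so their number is bounded. For fixed $n$ they cannot reach $r=0$ or $r=1$, so their number does not depend on $t$. This proves everything except the $L^2$ bound.

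Interior estimates for \eqref{Zeq} give
\[
|\T(r,t)|^2\ls r^4+\int_{-2}^2\int_{r/2}^{2r}\big(|\tau|^2+S^2+V_r^2\big)\,r'\,dr'\,dt'.
\]
Integrating against $dr/r$, we find $\|\T\|^2_{L^2(r\le r_1,\,dy)}\ls r_1^4+o(1)$ for each $r_1$. Since also $\T\to0$ uniformly, $\|\T\|_{L^2(r\le1,\,dy)}\to0$. Now multiply
\[
U_{yy}-(1-|\vp_y|^2-|U|^2)U=\T_1+i\T_2
\]
by $\overline U$ and integrate over $\mathcal N_K$. The $L^\infty$ bound controls the boundary terms, and \eqref{neck} follows.
\end{proof}

\subsection{ESTIMATE FOR MODULATION PARAMETERS}

Set $\e=\delta_n^{1/(8m)}$ and
\[
\nu_j=\frac{\s_j^{m-2}}{\s_{j-1}^m},\quad \vt_j=\Theta_j-\Theta_{j-1}-\pi\quad(2\le j\le N),\qquad \nu_1=\nu_{N+1}=\vt_1=0,\qquad g_j=\e+\nu_j .
\]
Differentiating the identity $\vp(\s_j(t),t)=(e^{i\Theta_j},0)$ gives
\begin{equation}\label{param}
\xi=-\big(b\,\s_j'/\s_j+c\big)\vp_y+(\Theta_j'+\Omega)\rR\vp\qquad\text{at }r=\s_j .
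\end{equation}
At this point $\vp_y$ and $\rR\vp$ are asymptotically orthonormal, and $c/b=\beta+O(\s_j^2)$. We also have
\begin{equation}\label{phase}
\vt_j'=\big[\Theta_j'+\Omega(\s_j)\big]-\big[\Theta_{j-1}'+\Omega(\s_{j-1})\big]+\int_{\s_j}^{\s_{j-1}}\Omega_r\,dr,\qquad r|\Omega_r|\ls|Z| .
\end{equation}

Next we define the force on the $j$th bubble. We identify tangent vectors along $\vp(\cdot,t)$ with complex numbers, using the parallel frame which equals $(\iota_j\ez,\rR\vp)$ at $y_j$. With $y_0=G(\e^3)$ and $y_{N+1}=-\infty$, let
\[
F_j=\frac1{8\s_j^2}\int_{y_{j+1}}^{y_{j-1}}k_j\T\,dy,\qquad k_j(y)=\exp\Big(-\iota_j\int_{y_j}^y\vp_3\,dy'\Big).
\]
On this interval $\iota_j\vp_3$ has the sign of $y-y_j$, and $\int(1-|\vp_3|)\,dy\le\int|U|^2dy\le C$. Therefore $k_j\asymp e^{-|y-y_j|}$, and
\begin{equation}\label{kern}
\s_j^{-2}k_j|\T|\ls\mathsf k(r/\s_j)\,|Z|,\qquad \mathsf k(\rho)=\min\{\rho^{2+m},\rho^{2-m}\}.
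\end{equation}
The function $\mathsf k$ is bounded because $m\ge2$.

\begin{lemma}\label{force}
For $1\le j\le N$ we have $F_j=\nu_je^{i\vt_j}+o(g_j)+O(\nu_{j+1}\s_{j+1}^2/\s_j^2)$, where the last term is absent if $j=N$.
\end{lemma}

\begin{proof}[\bf Proof]
Let $q=\vp_y-\iota_jv$. By \eqref{qeq}, $D_y(k_jq)=k_j\T$. Thus $8\s_j^2F_j$ is the difference of the endpoint values of $k_jq$. The lower endpoint contributes $O((\s_{j+1}/\s_j)^m)=O(\nu_{j+1}\s_{j+1}^2)$.

Suppose that $j=1$. By (c) and linear estimates for \eqref{Ueq}, $|q(y_0)|\ls\delta_n\e^{-3}$. Also $k_1(y_0)\ls\s_1^2\e^{-6}$. So the upper endpoint contributes $O(\e^{8m-9})=o(\e)$ to $F_1$.

Suppose that $j\ge2$. Lemma \ref{dec} and the identity $\int_0^\infty(1-\tanh y)\,dy=\log2$ give
\[
k_j(y_{j-1})=(4+o(1))\,\nu_j\s_j^2 .
\]
As $\iota_j=-\iota_{j-1}$, we have $q(y_{j-1})=2\p_yQ_{j-1}+o(1)$. It remains to follow the frame from $y_j$ to $y_{j-1}$. At the outer end of $Q_j$, the frame tends to the pair of horizontal vectors $(-e^{i\Theta_j},ie^{i\Theta_j})$. At the inner end of $Q_{j-1}$, the parallel field $\p_yQ_{j-1}/|\p_yQ_{j-1}|$ tends to $e^{i\Theta_{j-1}}$. The coordinates of this vector in that frame are $(\cos\vt_j,\sin\vt_j)$.

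Across $\mathcal N_K$, the horizontal part of a parallel unit field changes by at most $\int_{\mathcal N_K}|U||\vp_y|\,dy$. By \eqref{neck}, this tends to zero when $n\to\infty$ and then $K\to\infty$. Hence $q(y_{j-1})=2e^{i\vt_j}+o(1)$, which proves the lemma.
\end{proof}

\begin{lemma}\label{mod}
There is $\kappa'=\kappa'(m)>0$ with the following property. Let $r_n\to0$, $\Gamma_n\ge r_n^{1/2}$ and $0<\gamma<1$, and let $t_n$ stay in a compact subset of $(-2,2)$. Assume that, locally uniformly in $\rho=r/r_n>0$ and $(t-t_n)/r_n^2\le0$,
\begin{equation}\label{hyp}
|Z|\le(C+o(1))\,\Gamma_n(\rho^\gamma+\rho^{-\gamma}),\qquad f=o(\Gamma_n).
\end{equation}
(i). If $|\log(r_n/\s_j(t_n))|\to\infty$ for every $j$, then $Z(r_n,t_n)=o(\Gamma_n)$.

\noindent (ii). Suppose that $r_n=\s_j(t_n)$, that \eqref{hyp} holds without the term $\rho^\gamma$, and that at time $t_n$
\begin{equation}\label{tight}
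\lim_{K\to\infty}\limsup_{n\to\infty}\frac1{\Gamma_n}\int_{(y_{j+1},y_{j-1})\cap\{|y-y_j|>K\}}\mathsf k(\rho)|Z|\,dy=0 .
\end{equation}
Then at time $t_n$, locally uniformly in $\rho$ and up to errors $o(\Gamma_n)$,
\[
|Z|\ls|F_j|,\quad \frac{\s_j'}{\s_j}=-\beta-\kappa\re F_j,\quad
\Theta_j'+\Omega(\s_j)=\kappa'\Psi(1)\im F_j,\quad r\Omega_r=\kappa'\rho\Psi'(\rho)\im F_j .
\]
\end{lemma}

\begin{proof}[\bf Proof]
It suffices to argue along subsequences. By interior $L^p$ estimates for \eqref{Zeq}, the rescaled functions $Z/\Gamma_n$ converge locally uniformly, up to the final time. By \eqref{quasi} and Lemma \ref{dec}, the limit solves the system at a pole in case (i) and the system at a bubble in case (ii).

Lemma \ref{liou} now gives (i). In case (ii) it gives $V_r/\Gamma_n\to0$, $\zeta=A_1+iA_2\Psi$ and $S/\Gamma_n\to A_2\rho\Psi'$. By \eqref{kern} and \eqref{tight},
\[
\frac{F_j}{\Gamma_n}\to\frac1{8m}\int_0^\infty(A_1+iA_2\Psi)\,h^2\rho\,d\rho=\frac{A_1}{m\kappa}+i\,\frac{A_2}{\kappa'} .
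\]
Here we used $\int_0^\infty h^2\rho\,d\rho=2\pi/(m^2\sin(\pi/m))$, and the last equality defines $\kappa'$. The assertions follow from \eqref{param}.
\end{proof}

\subsection{POINTWISE ESTIMATE OF THE VARIABLE $Z$}

We use the following choice of points twice. Suppose that continuous functions $P_n\ge0$ are not uniformly bounded on some compact subinterval of $(-2,2)$. Take a larger interval $[-t_*,t_*]$ with $t_*<2$, and let $t_n$ maximize $(t_*-|t|)P_n(t)$. Along a subsequence there are $M_n\to\infty$ such that
\begin{equation}\label{pick}
P_n(t_n)\to\infty,\qquad P_n(t)\le2P_n(t_n)\quad\text{for }|t-t_n|\le M_n/P_n(t_n),
\end{equation}
and all these times lie in $[-t_*,t_*]$.

\begin{lemma}\label{rough}
For each $\gamma\in(0,1)$,
\[
|Z|\ls r^{-\gamma},\qquad |f|+|J|\ls r^{2-\gamma},\qquad \nu_j+|\s_j'/\s_j|\ls\s_j^{-\gamma}.
\]
\end{lemma}

\begin{proof}[\bf Proof]
Let $P_n(t)=\max_{r\le1}r^\gamma|Z|$. By \eqref{kern}, $|F_k|\ls P_n\s_k^{-\gamma}$. Lemma \ref{force} and downward induction on $k$ give
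\begin{equation}\label{nuk}
\nu_k\ls(1+P_n)\,\s_k^{-\gamma}.
\end{equation}
In view of this bound, \eqref{param} and $|J_r|\le r|\tau|$, it suffices to show that $P_n$ is bounded.

Suppose not. Choose $t_n$ as in \eqref{pick}, let $r_n$ attain the maximum, and set $\Gamma_n=|Z(r_n,t_n)|$. Then $\Gamma_n\ge P_n(t_n)\to\infty$, and $r_n^2\Gamma_n\to0$ by \eqref{quasi}. Moreover,
\begin{equation}\label{dom}
|Z|\le2\Gamma_n(r_n/r)^\gamma\qquad\text{for }r\le1,\quad |t-t_n|\le M_n/\Gamma_n .
\end{equation}
By Lemma \ref{mod}(i), $r_n\asymp\s_j(t_n)$ for some $j$ along a subsequence.

Consider any sequence of times for which $\Gamma_n|t-t_n|$ is bounded and $\s_j(t)\asymp r_n$. At these times \eqref{dom} gives all the hypotheses of Lemma \ref{mod}(ii). By \eqref{nuk} and Lemma \ref{force},
\[
F_j=\nu_je^{i\vt_j}+o(\Gamma_n).
\]
At $t=t_n$, the bound $|Z|\ls|F_j|+o(\Gamma_n)$ shows that $j\ge2$ and that, along a subsequence, $\nu_j(t_n)/\Gamma_n\to\nu_*\in(0,\infty)$.

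By \eqref{param} and \eqref{dom}, both $\s_{j-1}'/\s_{j-1}$ and $\Theta_{j-1}'+\Omega(\s_{j-1})$ are $o(\Gamma_n)$ at the times considered. By \eqref{dom} and dominated convergence, the integral in \eqref{phase} equals $\kappa'(1-\Psi(1))\im F_j+o(\Gamma_n)$. Thus
\[
\s_j'/\s_j=-\kappa\nu_j\cos\vt_j+o(\Gamma_n),\qquad \vt_j'=\kappa'\nu_j\sin\vt_j+o(\Gamma_n).
\]
We pass to the time variable $\Gamma_n(t-t_n)$. Along a subsequence, $\s_j/\s_j(t_n)$ and $\vt_j$ (modulo $2\pi$) converge to a maximal solution of
\[
\dot\Lambda=-\kappa\nu_*\Lambda^{m-1}\cos\vt,\qquad \dot\vt=\kappa'\nu_*\Lambda^{m-2}\sin\vt,\qquad \Lambda(0)=1,
\]
on compact subsets of its interval of existence. By \eqref{pick} and \eqref{nuk}, $\nu_*\Lambda^{m-2}\ls\Lambda^{-\gamma}$ on that whole interval. Hence $\Lambda$ is bounded above.

On the other hand, $\cos\vt$ is nonincreasing. If $\cos\vt(0)<0$, then $\dot\Lambda$ is bounded below by a positive constant for positive times. If $\cos\vt(0)\ge0$, then $\cos\vt>0$ for negative times, and $\Lambda$ grows at least linearly in the backward direction. In either case the bound on $\Lambda$ makes the solution global in that direction, and then $\Lambda\to\infty$. This is a contradiction.
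\end{proof}

\begin{prop}\label{local}
Every concentrating sequence satisfies
\begin{equation}\label{sharp}
|Z|\ls\mathsf p:=r^{1/2}+\sum_{k=1}^N\mathsf p_k,\qquad \mathsf p_k=g_k\min\{r/\s_k,\ \s_k/r\}^{1/2},
\end{equation}
and
\begin{align}
\s_j'/\s_j&=-\beta-\kappa\nu_j\cos\vt_j+o(g_j),&&1\le j\le N,\label{ode1}\\
\vt_j'&=\kappa'\nu_j\sin\vt_j-\kappa'\Psi(0)\,\nu_{j-1}\sin\vt_{j-1}+o(g_j+g_{j-1}),&&2\le j\le N.\label{ode2}
\end{align}
In particular, $\s_1'/\s_1=-\beta+o(\delta_n^{1/(8m)})$.
\end{prop}

\begin{proof}[\bf Proof]
We use Lemma \ref{rough} with $\gamma=1/(4m)$. It gives $g_k\ls\s_k^{-\gamma}$ and $\s_k/\s_{k-1}\ls\s_k^{1/m}$. Since $\s_1^\gamma\le\e^2$, it follows that
\begin{equation}\label{off}
\s_j^{1/2}+\sum_{k\ne j}\mathsf p_k(\s_j)\ls\e^2=o(g_j),\qquad F_j=\nu_je^{i\vt_j}+o(g_j).
\end{equation}
We need two more properties of the weight $\mathsf p$.

First, it varies slowly in time. That is, if $r\to0$ and $|t-t'|\ls r^2$, then $\mathsf p(r,t')/\mathsf p(r,t)\to1$. To see this, note that $|(\s_k^\gamma)'|\ls1$ and $r^2=o(r^{4\gamma})$. If $\s_k(t)\ge r^4$, then $\s_k$, $\s_{k-1}$ and $\mathsf p_k$ change by factors $1+o(1)$. Otherwise $\s_k\ls r^4$ at both times, and $\mathsf p_k\ls\s_k^{1/2-\gamma}r^{-1/2}\ls r=o(\mathsf p)$.

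Second,
\begin{equation}\label{tail}
\int_{y_{j+1}}^{y_{j-1}}\mathsf k(r/\s_j)\,(\mathsf p-\mathsf p_j)\,dy=o(g_j).
\end{equation}
Indeed, on this interval each term of $\mathsf p-\mathsf p_j$ is a multiple of $r^{1/2}$ or of $r^{-1/2}$. So \eqref{tail} follows from \eqref{off}, except for the increasing terms when $m=2$. Their integral is bounded by a constant times their value at $y_{j-1}$. This value is $\e^{3/2}=o(\e)$ if $j=1$. If $j\ge2$, it is $O(\s_{j-1}^{-\gamma})$, which is $o(\nu_j)$ because $\nu_j=\s_{j-1}^{-2}$.

Now let $P_n(t)=\max_{r\le1}|Z|/\mathsf p$. This function is continuous, since $Z=O(r)$ at the axis for each smooth solution. Suppose that it is unbounded. Choose $t_n$ as in \eqref{pick}, let $r_n$ attain the maximum, and put $\Gamma_n=|Z(r_n,t_n)|$.

Lemma \ref{rough} gives $P_n(t_n)\ls r_n^{-1}$. Hence $r_n\to0$, and the time interval in \eqref{pick} is much longer than $r_n^2$. Also $\Gamma_n\ge r_n^{1/2}$, while $|f|\ls r^{3/2}$. Since $\mathsf p$ varies slowly in time and $|r\mathsf p_r|\le\mathsf p/2$, condition \eqref{hyp} holds with exponent $1/2$. By Lemma \ref{mod}(i), $r_n\asymp\s_j(t_n)$ for some $j$ along a subsequence.

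Then $\Gamma_n\asymp P_n(t_n)g_j$ by \eqref{off}. Moreover, \eqref{off} and \eqref{tail} give the hypotheses of Lemma \ref{mod}(ii). We obtain
\[
\Gamma_n\ls|F_j|+o(\Gamma_n)\ls g_j+o(\Gamma_n),
\]
which contradicts $P_n(t_n)\to\infty$. This proves \eqref{sharp}.

Lemma \ref{mod}(ii) now applies at every sequence of times, with $\Gamma_n=g_j$. Together with \eqref{off}, it gives \eqref{ode1}. For \eqref{ode2}, we apply it at both $\s_j$ and $\s_{j-1}$ and use \eqref{phase}. By \eqref{sharp}, the part of the integral over $K\s_j\le r\le\s_{j-1}/K$ is $O(K^{-1/2}(g_j+g_{j-1}))$. Letting $K\to\infty$ completes the proof.
\end{proof}

\section{PROOF OF THE MAIN THEOREM}

We shall apply Sect.~III along arbitrary sequences of times. Its conclusions then hold along the full time variable.

\begin{proof}[\bf Proof of Theorem \ref{main}]
\textbf{Step 1. Global existence.} Suppose that $T<\infty$. By \eqref{int1}, $\vp$ extends smoothly to $t=T$ for $r>0$. The limit has finite energy, so $U(r,T)\to0$ as $r\to0$. By \eqref{energy}, \eqref{hardy} and interpolation with \eqref{int1}, we have $r^2|\vp_t|\to0$ as $(r,t)\to(0,T)$. Integrating in time, we find for each $\eta>0$ that
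\begin{equation}\label{outer}
U(r,t)\to0\qquad\text{as }(r,t)\to(0,T)\text{ with }r\ge\eta\sqrt{T-t}.
\end{equation}
Hence rescaling by $\ell=\frac12\sqrt{T-t_n}$ around any times $t_n\to T$ gives a concentrating sequence. By Lemma \ref{dec}, for $t$ near $T$ the zeros of $\vp_3$ in $(0,\frac12\sqrt{T-t}\,]$ are simple and are $o(\sqrt{T-t})$. In particular, their number is constant.

If there is a zero, Proposition \ref{local} gives $\s_1'/\s_1=o(1/(T-t))$. Then $\s_1\gtrsim(T-t)^{1/4}$, which contradicts $\s_1=o(\sqrt{T-t})$.

If there is none, then \eqref{neck}, \eqref{outer} and \eqref{int2} give $|U|+|\vp_y|\to0$ as $(r,t)\to(0,T)$. By \eqref{Ueq}, we have $|U|_t\le\Delta_2|U|-r^{-2}|U|$ near $(0,T)$. Comparison with a multiple of $r$ gives $|U|\le Cr$. By \eqref{int2}, $\nabla\psi$ stays bounded, so the solution can be continued. Therefore $T=\infty$.

\medskip\noindent\textbf{Step 2. The outermost scale.} Let $t_n\to\infty$. By Lemma \ref{basic}, a subsequence of $\vp(\cdot,t_n)$ converges locally smoothly in $r>0$ to a finite-energy solution of $\tau=0$. Such a solution satisfies
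\[
\p_r\big(r^2|\vp_r|^2-b^2|U|^2\big)=-2\mu^2r|U|^2 .
\]
The expression in parentheses is monotone and belongs to $L^1(dr/r)$, so it vanishes. Thus $U=0$. Together with \eqref{hardy}, this shows that $U\to0$ uniformly on $r\ge r_1$ for each $r_1>0$.

It follows that the time translates of the solution by $t_n$ form a concentrating sequence. So $N$, $\s_j$ and $\Theta_j$ are defined for all large $t$, and $\s_1'/\s_1\to-\beta$ if $N\ge1$.

Let $p=19/10$, and suppose first that $N\ge1$. Since $p<m$, we deduce from \eqref{Ueq}, \eqref{int2} and \eqref{neck} that, for large $K$ and $t$,
\begin{equation}\label{sub}
|U|_t\le\Delta_2|U|-p^2(r^{-2}+\beta)|U|\qquad\text{for }r\ge K\s_1(t).
\end{equation}
If $\s_1\ls e^{-\beta't}$ with $0<\beta'\le\beta$, then comparison gives $|U|\ls e^{-p\beta't}(1+r^{-p})$.

We first take $\beta'=\beta/2$. As $|U|\le|U|^{1/p}$, condition (c) holds with $\delta_n=Ce^{-\beta t_n/2}$. So $\e$ may be taken to decay exponentially. Integrating \eqref{ode1} gives the formula for $\s_1$ in (iii). We may now take $\beta'=\beta$, and obtain
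\begin{equation}\label{decay}
|U|\ls e^{-p\beta t}(1+r^{-p}),\qquad \|U\|_{L^2(r\ge1/2)}+\|\vp_r\|_{L^2(r\ge1)}\ls e^{-p\beta t}.
\end{equation}
For the second estimate, multiply \eqref{sub} by $|U|$ times a cutoff supported in $r\ge1/4$, integrate, and then use \eqref{int2}.

If $N=0$, then \eqref{sub} holds for all $r>0$, and we compare with $Ce^{-p\beta t}\min\{1,r^p\}$. This gives \eqref{decay} again, and with \eqref{int2} it proves (i) in this case.

\medskip\noindent\textbf{Step 3. The inner scales.} We prove by induction on $j\ge2$ that $\cos\vt_j\to1$ and, if $m\ge3$, that $\kappa\nu_j\to\beta_j-\beta$.

If $m=2$, then $\nu_j=\s_{j-1}^{-2}\to\infty$ and $\nu_{j-1}=o(\nu_j)$. If $m\ge3$, the induction hypothesis (or Step 2 when $j=2$) shows that $\nu_{j-1}$ is bounded, $\nu_{j-1}\sin\vt_{j-1}\to0$ and $\s_{j-1}'/\s_{j-1}\to-\beta_{j-1}$. Then \eqref{ode1} gives
\begin{equation}\label{logistic}
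(\log\nu_j)'=(m-2)(\beta_j-\beta-\kappa\nu_j\cos\vt_j)+o(1+\nu_j),
\end{equation}
so that $\liminf\nu_j>0$. In both cases \eqref{ode2} becomes
\[
\vt_j'=\nu_j(\kappa'\sin\vt_j+o(1)),\qquad \int^\infty\nu_j\,dt=\infty .
\]
Hence $\cos\vt_j$ tends to $1$ or to $-1$. In the second case, \eqref{ode1} shows that $\s_j/\s_{j-1}$ is eventually increasing. This is impossible, since that ratio tends to zero. Thus $\cos\vt_j\to1$.

For $m\ge3$, \eqref{logistic} now gives $\kappa\nu_j\to\beta_j-\beta$. This closes the induction and proves (iv). For $m=2$ we have $(\log\s_j)'\sim-\kappa\s_{j-1}^{-2}$ with $\kappa=16/\pi$. Moreover,
\[
(\s_1^{-2})'\sim\tfrac12\mu^2\s_1^{-2},\qquad (\s_{j-2}^2/\s_{j-1}^2)'\sim2\kappa\,\s_{j-1}^{-2}\quad(j\ge3).
\]
So (iv) follows from l'H\^opital's rule.

\medskip\noindent\textbf{Step 4. The remainder.} Let $N\ge1$ and $\varrho=\s_1^{4/9}$. From now on, $\delta>0$ may decrease from line to line. By \eqref{decay} and \eqref{int2}, the part of $\|z\|_X$ coming from $r\ge\varrho$ is $O((\s_1/\varrho)^p)=O(\s_1^{19/18})$. The same bound holds for $|U|+|\vp_y|$ at $r=\varrho$.

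By \eqref{sharp} and \eqref{off},
\begin{equation}\label{Zout}
|Z|\ls r^{1/2}+\e\,(\s_1/r)^{1/2}\qquad\text{for }\s_1\le r\le1 .
\end{equation}
For $r\le\s_1$ we have $|Z|\ls r^{-1/2}$. Hence $\|\T\|_{L^2(r\le\varrho,\,dy)}\ls\s_1^{10/9}$. By (iv), we also have $(\s_k/\s_{k-1})^{m/2}\ls\s_1^{1+\delta}$ for $k\ge2$.

In this step we take $y_0=G(\varrho)$. Divide $(-\infty,y_0]$ into intervals $I_j\ni y_j$ at the points $(y_k+y_{k-1})/2$, $2\le k\le N$. Let $q=\vp_y-\iota_jv$. For $y\in I_j$, integrate $D_y(k_jq)=k_j\T$ from $y$ to $y_{j-1}$ if $y\ge y_j$, and from $y$ to $y_{j+1}$ otherwise. Since $k_j\asymp e^{-|y-y_j|}$, Young's inequality and the preceding bounds give $\|q\|_{L^2(I_j,\,dy)}\ls\s_1^{1+\delta}$.

The difference $d=\vp-Q_j$ vanishes at $y_j$ and satisfies
\begin{equation}\label{diff}
\tfrac12\p_y|d|^2=\langle q,d\rangle-\tfrac12\iota_j(\vp_3+Q_{j,3})|d|^2,\qquad |d_y|\le|q|+2|d| .
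\end{equation}
Both $\iota_j\vp_3$ and $\iota_jQ_{j,3}=\tanh(y-y_j)$ have the sign of $y-y_j$. Integrating away from $y_j$, we get $\|d\|_{H^1(I_j,\,dy)}\ls\s_1^{1+\delta}$. The tails of the other bubbles satisfy the same bound on $I_j$. Finally, replacing $y-y_j$ by $m\log(r/\s_j)$ changes $Q_j$ by $O(\s_j^2|\log\s_j|)$ in $H^1(r\le1,\,dy)$. This proves (i).

\medskip\noindent\textbf{Step 5. The velocity and the phase.} By \eqref{decay} and $|U|\le1$,
\[
\int_0^\infty|J|\,dr\le\|\vp_r\|_{L^2}\|U\|_{L^2}\ls e^{-\beta t}\qquad(t\ge0).
\]
For large $t$ we have $|J|\ls\min\{r^{3/2},|U|\}$ on $r\le1$ and $|J|\ls r|U|$ on $r\ge1$. Thus $\|J/r^2\|_{L^2}\ls e^{-\delta t}$.

The differences $V-V^{lin}$ and $w-w^{lin}$ solve heat equations with zero initial data on $\R^2$ and $\R^4$, respectively. Their sources are $-\mu\operatorname{div}(Jx/r^2)$ and $-m\operatorname{div}(Jx/r^4)$. We have just bounded the vector fields under the divergence in $L^1$ and in $L^2$.

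We split Duhamel's integrals at time $t/2$. By the heat kernel bounds, the early parts are $O(t^{-1})$ in $L^2(\R^2)$ and $O(t^{-3/2})$ in $L^2(\R^4)$, respectively. Both are $O(t^{-3/2})$ in $L^\infty$. By the energy inequality, the late parts are $O(e^{-\delta t})$ in the respective $L^2$ spaces. This proves (ii).

Now let $N\ge1$ and assume $\delta\le\beta$. By averaging, there is $r_*\in[e^{-\delta t/4},2e^{-\delta t/4}]$ at which both late parts are $O(e^{-\delta t/2})$. Hence $\Omega(r_*,t)=\Omega^{lin}(0,t)+O(t^{-3/2})$. By \eqref{param} and \eqref{Zout},
\[
|\Theta_1'+\Omega(\s_1)|+|\Omega(r_*)-\Omega(\s_1)|\ls\e+r_*^{1/2},
\]
and the right side decays exponentially. Therefore $\Theta_1'=-\Omega^{lin}(0,t)+O(t^{-3/2})$. This completes (iii).
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{small}]
Here $o(1)$ refers to $\delta_*\to0$. Let $q=\vp_r-mv/r$. The boundary values of $\vp$ give
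\[
E-2m=\frac12\int|q|^2+\mu^2|U|^2+V^2+(W^*/r)^2 .
\]
By the first inequality in \eqref{energy}, $\sup_t(E-2m)+\int_0^\infty\mathcal D\,dt=o(1)$.

Let $\s$ be any zero of $\vp_3(\cdot,t)$. Identity \eqref{diff}, now in the variable $m\log r$, and a continuity argument show that $\vp$ is uniformly $o(1)$-close to a rotation of $\bh(r/\s)$. Hence all the zeros agree up to a factor $1+o(1)$, and $N=1$. Put $\mathcal M=\int(1-\vp_3)$. Since $\int_0^\infty\bh_1^2\bh_3\,\rho\,d\rho>0$, the same closeness gives
\[
\s^2\ls\mathcal M\asymp\|U\|_{L^2}^2\asymp\int|U|^2\vp_3,\qquad \mathcal M=o(1).
\]

The director equation yields
\[
\mathcal M'=-\int|q|^2\vp_3-\mu^2\int|U|^2\vp_3,\qquad D_r(rq)=r(\tau-\mu^2\vp_3v)+m\vp_3q .
\]
We have $\vp_3<0$ for $r\le\s/2$ and $\vp_3>0$ for $r\ge2\s$. Integrating the second identity from the axis gives $|q|\ls\|\tau\|_{L^2}+\s$ for $r\le2\s$. Hence $\mathcal M'\le(C\mathcal D-2c_0)\mathcal M$ for some $c_0>0$. Consequently
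\[
\|U(t)\|_{L^2}\ls\bar\s(t):=\s_{in}e^{-c_0t}.
\]

Rescale around a time $t$ by $\ell=\min\{\sqrt t/2,\ \bar\s^{1/(64m)}\}$. Whenever $\delta_*\to0$ and $t/\s_{in}^2\to\infty$, this gives a concentrating sequence. By \eqref{hardy}, we may take $\delta_n=C(\bar\s/\ell)^{1/2}$. So Proposition \ref{local} shows that, for $K$ large and $\delta_*$ small, the zero is unique for $t\ge K\s_{in}^2$ and satisfies
\[
|\s'/\s+\beta|\le\ell^{-2}(\bar\s/\ell)^{1/(16m)}.
\]
The integral of the right side over $t\ge K\s_{in}^2$ is at most $CK^{-1/(32m)}+o(1)$. We fix $K$ so that the first term is much smaller than $\varepsilon$.

For $t\le K\s_{in}^2$, the smallness of the dissipation and \eqref{hardy} give
\[
\s_{in}^{-2}\int_0^{2\s_{in}}|\vp(t)-\vp_{in}|^2\,r\,dr\le K\int_0^t\!\int_0^{2\s_{in}}|\vp_t|^2\,r\,dr\,dt'=o(1).
\]
Thus $\s/\s_{in}=1+o(1)$ on this initial interval, and the corollary follows.
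\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{one}]
By scaling, we may assume $\mu=1$. The system reduces to
\[
\alpha_t=\Delta_2\alpha-(r^{-2}+1)\sin\alpha\cos\alpha,\qquad \alpha(0,t)=\pi .
\]
The comparison principle holds for bounded continuous sub- and supersolutions equal to $\pi$ on the axis. Indeed, the singular coefficient in the equation for their difference has the favorable sign near $r=0$. Put $s=r^2$ and $\alpha=2\arctan(\lambda(s,t)/r)$. Up to a positive factor, the equation becomes
\[
\mathcal P\lambda:=\lambda_t-4s\lambda_{ss}+\lambda-\frac{2\lambda}{s+\lambda^2}\big(\lambda^2+4\lambda\lambda_s-4s\lambda_s^2\big)=0 .
\]

(i). For $0\le t<t_*$, let
\[
A=(t_*-t)^2/4,\qquad Y=s+A^2,\qquad \bar\lambda=A-Y^{5/4}.
\]
For small $Y$ we have $\bar\lambda_t\ge-A^{1/2}\ge-Y^{1/4}$ and $|\bar\lambda|\ls Y^{1/2}$. Also $\bar\lambda^2/(s+\bar\lambda^2)=A^2/Y+o(1)$ as $Y\to0$. Therefore
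\[
\mathcal P\bar\lambda\ge Y^{1/4}\Big(-1+\frac{5s}{4Y}+\frac{10A^2}Y-o(1)\Big)>0
\]
on $s\le s_0$, provided $s_0$ and $t_*$ are small.

Take $\lambda_{in}=\chi(s/s_0)(A(0)/2-s)$, where $\chi$ is a smooth cutoff equal to $1$ on $[0,2]$. Then $\lambda_{in}\le\bar\lambda(\cdot,0)$ on $[0,s_0]$. For $t_*$ small compared with $s_0$, at $s=s_0$ we have
\[
\lambda_{in}\le-s_0/2<-2s_0^{5/4}\le\bar\lambda .
\]
Near $s=s_0$ the data are smooth uniformly in $t_*$, and the nonlinearity is bounded. So $\lambda\le\bar\lambda$ at $s=s_0$ up to time $t_*$, if $t_*$ is small enough. By comparison, the inequality holds on $[0,s_0]$.

If the solution were smooth up to time $t_*$, we would get $\alpha(r,t_*)<0$ for small $r>0$, although $\alpha(0,t_*)=\pi$. Hence it blows up. Finally, $E(0)\to2+O(s_0)$ as $t_*\to0$, and $s_0$ is arbitrarily small.

\medskip (ii). For large $t$ put $\e=e^{-2t}$, $\eta=t^{-1/4}$ and $d=(1\pm5\eta)/(8t)$. Let $A$ solve $A'/A=4d(1\pm\eta)$ with $A\sim\sqrt t$. Define
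\[
\lambda^\pm=e^{-t}AH,\qquad H=1\pm\eta s+d\,s\log\frac{s+\e}{s+t}.
\]
We have $|H_s|\ls1$ and $|s\log\frac{s+\e}{s+t}|\ls1+s\log t$. In particular, $H\ge1/2$ for the plus sign. Moreover,
\[
sH_{ss}=d-\frac{d\,\e^2}{(s+\e)^2}+O(s/t^2).
\]
Let $\mathsf n=2(\lambda^\pm)^2/(s+(\lambda^\pm)^2)$. Where $H>0$, these formulas give, uniformly in $s$ as $t\to\infty$,
\begin{equation}\label{barrier}
\frac{e^t}A\,\mathcal P\lambda^\pm=\pm(1+o(1))\frac{\eta(2+s)}{4t}+\frac{4d\,\e^2}{(s+\e)^2}-\mathsf n\Big[H+4H_s-\frac{4sH_s^2}H\Big].
\end{equation}

For $s\le t^4\e$, the bracket equals $\mp\eta(1+o(1))$, and $\mathsf n\ge\e/(s+\e)$. Since $d=o(\eta)$, the right side of \eqref{barrier} has the sign $\pm$.

For $s\ge t^4\e$ and $0<\lambda^\pm\le1$, the last two terms are $O(t^{-3}(1+s))$. Indeed, if $H\le2$, then $\mathsf n\ls t^{-3}H^2$. If $H>2$, then $s\ge1$ and $\mathsf n\le2\lambda^+/s\ls e^{-t}A$. So the sign is again $\pm$.

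Finally, $\lambda^+\ge1$ only where $s\ge1$, and there $\mathcal P1\ge0$. We conclude that $\max\{\lambda^-,0\}$ is a subsolution and $\min\{\lambda^+,1\}$ is a supersolution for $t\ge t_0$, where $t_0$ is a large constant.

If $\s_{in}\le e^{-t_0}$, the datum $\lambda_{in}=\s_{in}e^{-ks}$ lies below the supersolution at time $t_0$. At a time $t_1$, the subsolution is $O(e^{-t_1}\sqrt{t_1})$ and is supported in $s\le t_1^{1/4}$. So it lies below $\lambda_{in}$ when $t_1$ is large. Therefore
\[
\max\{\lambda^-(s,t+t_1),0\}\le\lambda(s,t)\le\min\{\lambda^+(s,t+t_0),1\}.
\]
On bounded time intervals this gives $0\le\pi-\alpha\le Cr$. Interior estimates then bound $\nabla\psi$, so the solution is global. A zero $\s$ of $\vp_3$ satisfies $\s=\lambda(\s^2,t)$. The upper barrier gives first $\s\le1$ and then $\s\ls\sqrt t\,e^{-t}$. The lower barrier gives $\s\gtrsim\sqrt t\,e^{-t}$.
\end{proof}

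\end{document}
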